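\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\St}{St}
\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}

\title[The identification problem on non-star-shaped bodies]{The identification problem for the attenuated X-ray transform on bodies that are not star-shaped}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
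We prove that the attenuated X-ray transform $X_af$ determines both the attenuation $a$ and the source $f$ when the body has an analytic contour and is not star-shaped, provided that the source does not vanish to infinite order on an arc of the contour. This holds for all smooth pairs, and for all piecewise smooth ones with analytic interfaces. Two disjoint disks form such a body, while uniqueness fails for one disk. For a body of any shape, $a$ is determined at every point about which the body is not star-shaped. The results are global, they need no smallness, genericity or non-trapping assumption, and they extend to higher dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $a$ and $f$ be compactly supported functions in the plane, an attenuation and a source. The attenuated X-ray transform is
\begin{equation}\label{X}
X_af(x,\theta)=\int e^{-Ba(x+t\theta,\theta)}f(x+t\theta)\,\d t,\qquad Ba(x,\theta)=\int_0^\infty a(x+t\theta)\,\d t,
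\end{equation}
where $x\in\R^2$, $\theta\in S^1$. The \emph{Identification Problem} asks if $X_af$ determines the pair $(a,f)$. It models Single Photon Emission Computerized Tomography (SPECT) done without a transmission scan, and also passive gamma emission tomography of nuclear fuel.

If $a$ is given, the data determine $f$ \cite{ABK,Novikov}. For unknown $a$, Natterer studied finitely many point sources \cite{Natterer}, and Hertle and Solmon studied constant attenuation \cite{Hertle,Solmon}. Stefanov \cite{Stefanov} treated general smooth pairs. He found the Hamiltonian flow governing the linearized problem. He proved local uniqueness and H\"older stability near pairs with an injective linearization, for perturbations supported in a set that is non-trapping for that flow. He also showed that radial pairs are not identifiable. Numerical experiments can be found in \cite{LQS}.

The global theorems in the literature prescribe the form of the attenuation. Holman and Richardson \cite{HR1,HR2} recover a piecewise constant $a$; in \cite{HR2}, the source is piecewise $C^2$, the interfaces are analytic, and a non-cancellation condition is imposed. Heikkil\"a, Helin, Holman, Jathar and Railo \cite{HHHJR} prove uniqueness and stability when $a$ and $f$ are constant on each of several known disks. Other results use the additional information carried by scattered photons \cite{CMOR,WH}.

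We give a condition on the shape of the body under which smooth pairs are identifiable with no restriction on their form. Let $\Omega$ be a bounded open set with analytic boundary, outside of which $f=0$ and $a$ is known. Inside, $a$ and $f$ are arbitrary smooth functions, which may also jump across unknown analytic curves. We assume that $f$ does not vanish to infinite order on an arc of $\partial\Omega$; a source positive at the boundary qualifies. Let $\St(\Omega)$ be the set of points about which $\Omega$, with its cavities filled, is star-shaped. Theorem~\ref{thm_main} says that
\begin{equation}\label{main}
X_af=X_{\tilde a}\tilde f\quad\Longrightarrow\quad \supp(\tilde a-a)\subset\St(\Omega).
\end{equation}
\emph{If the body is not star-shaped, the data therefore determine both $a$ and $f$.} This covers any body made of two or more separate pieces, such as a pair of legs, a torso with the arms beside it, or an assembly of emitting rods with variable coefficients. For a star-shaped body, one convex inclusion of the source outside $\St(\Omega)$ is enough, see Corollary~\ref{cor_incl}. Theorem~\ref{thm_n} is the version in $\R^n$.

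The proof uses the boundary of the body as a transmission source. Consider a line that touches $\partial\Omega$, escapes to infinity on one side, and runs into the body on the other. A nearby line at depth $\eps^2$ cuts a short chord off $\Omega$. The contribution $J$ of that chord to the data extends smoothly to negative $\eps$, and satisfies
\begin{equation}\label{refl0}
J(-\eps)=-e^{Y(\eps)}J(\eps),
\end{equation}
where $Y$ is the integral of the jump of $a$ over the chord. The attenuation further along the line multiplies $J$ by an even function of $\eps$, which drops out of \eqref{refl0}. This gives the Taylor series of $a$ at the boundary. The opposite direction of the line then gives that of $f$. Going back to the first direction, we get the X-ray transform of $a$ over the rest of the line, to infinite order along the curve of tangent lines. This is done in Section~\ref{sec_tangent}. In Section~\ref{sec_linear} we show that such information propagates along the family of tangents. In Section~\ref{sec_nonlin} we show that the tangents that can be reached sweep all of $\Omega\setminus\St(\Omega)$.

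Some of the ingredients have a history. Reading transmission data off singular sources is Natterer's idea \cite{Natterer}. Expansions at tangent lines were used to recover jumps of $a$ in \cite{HR2}, and \eqref{refl0} can be seen as an exact form of that argument, valid to all orders. Lines touching one rod and meeting another appear in \cite{HHHJR}. Section~\ref{sec_linear} rests on a vanishing theorem of Boman \cite{Boman1}, who applied it to Radon transforms in \cite{Boman2}, and on a moment argument of the kind used in \cite{HSSW,Strichartz}.

The results have limits. We prove no stability, and the method needs an analytic contour. We also do not decide what happens inside $\St(\Omega)$ in general; for a convex body, \eqref{main} is empty. Section~\ref{sec_radial} shows that \eqref{main} cannot be improved for the disk, and that the condition on $f$ at the boundary cannot be dropped for any body.

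\section{Preliminaries}

\subsection{Piecewise smooth functions}
An \emph{analytic domain} in $\R^n$ is a bounded open set, not necessarily connected, whose boundary is a real analytic hypersurface with the set lying on one side of it. Let $\cP$ be the space of finite sums
\[
\sum_j H_j\one_{D_j},\qquad H_j\in C_0^\infty(\R^n)\ \text{real valued},\quad D_j\ \text{analytic domains}.
\]
We call the connected components of the $\partial D_j$ \emph{interfaces}. They may cross each other. The space $\cP$ contains $C_0^\infty(\R^n)$, and also $C^\infty(\bar\Omega)$, extended by zero, for any analytic domain $\Omega$. Except in Theorem~\ref{thm_n} and Lemma~\ref{lem_exit}, we take $n=2$.

We write $Ih=X_0h$ for the X-ray transform. A line meets an interface in finitely many points, so for $a,f\in\cP$, the data $X_af$ depend continuously on the directed line. They are smooth near a line that meets the interfaces only transversely, and only at points lying on a single interface. Indeed, \eqref{X} then splits into integrals of smooth functions between smooth limits.

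Let $S$ be a union of finitely many interfaces, and let $\ell_y$ denote the tangent line at $y$. We call $y\in S$ \emph{regular} if it lies on a single interface, the curvature at $y$ is not zero, and every other point of $\ell_y\cap S$ is a transversal intersection with a single interface.

\begin{lemma}\label{lem_reg}
All but finitely many points of $S$ are regular.
\end{lemma}

\begin{proof}
The other points form a compactly contained subanalytic subset of $S$, which is finite unless it contains an arc \cite{BM}. Distinct interfaces meet in finitely many points, the curvature has finitely many zeros, and finitely many tangents pass through a given point. It remains to exclude an arc of points whose tangents touch $S$ again. On a short arc with non-zero curvature, the open forward tangent half-lines are the level sets of a smooth submersion, and so are the backward ones. The half-lines tangent to an interface correspond to the critical values of that submersion restricted to the interface. By Sard's theorem, they do not fill an arc.
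\end{proof}

\subsection{A parameterization by slopes}
Near the $x_1$ axis, we write lines as $x_2=p+\mu x_1$. Let $\gamma$ be the graph $x_2=\psi(x_1)$ of an analytic function with $\psi(0)=\psi'(0)=0$, and $\psi''(x_1)>0$ for $x_1\ne0$. The tangent at $x_1=s$ has $\mu=\psi'(s)$ and $p=\psi(s)-s\psi'(s)$. The tangents therefore form a $C^1$ curve
\begin{equation}\label{dual}
p=p_0(\mu),\qquad p_0'(\mu)=-s,\qquad p_0(0)=p_0'(0)=0,
\end{equation}
which is analytic for $\mu\neq0$.

\subsection{Analytic wave front sets}
We use three known facts.
\begin{itemize}
\item[(F1)] Let $h$ be bounded and compactly supported, and $N(p,\mu)=\int h(t,p+\mu t)\,\d t$. Every covector in $\WF_A(N)$ over $(p,\mu)$ has the form $\sigma(\d p+t\,\d\mu)$ with $(t,p+\mu t)\in\supp h$. This follows from the rules for pull-backs and integration along fibers in \cite[Section~8.5]{Hormander}.
\item[(F2)] If a distribution $N$ vanishes on one side of a $C^2$ curve near a point of $\supp N$ on that curve, then the conormals to the curve at that point belong to $\WF_A(N)$ \cite[Theorem~8.5.6]{Hormander}.
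\item[(F3)] If $C$ is a real analytic submanifold whose conormal bundle does not meet $\WF_A(N)$, and $N$ and all its derivatives restrict to zero on $C$, then $N=0$ in a neighborhood of $C$ \cite{Boman1}.
\end{itemize}

\section{A linear problem: X-ray transforms vanishing to infinite order on a curve}\label{sec_linear}

\begin{proposition}\label{pr_sweep}
Let $h\in\cP$. Let $\gamma$ be an analytic arc through $y_0\notin\supp h$, whose curvature is non-zero and of one sign on $\gamma\setminus\{y_0\}$. Assume that for every $y\in\gamma\setminus\{y_0\}$, the function $Ih$ is smooth near $\ell_y$ and vanishes to infinite order at $\ell_y$. If $\ell_y\cap\supp h=\emptyset$ for a sequence of points $y\to y_0$, then $\ell_{y_0}\cap\supp h=\emptyset$.
\end{proposition}

\begin{proof}
Choose coordinates as in \eqref{dual}, with $y_0=0$. There is $\delta>0$ so that $h(t,p+\mu t)=0$ for $|t|<\delta$ and $(p,\mu)$ near $(0,0)$. For such $(p,\mu)$, set
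\[
N_k(p,\mu)=\int t^{-k}h(t,p+\mu t)\,\d t,\qquad k=0,1,\dots
\]
These functions are continuous, and $N_0=(1+\mu^2)^{-1/2}Ih$.

\emph{Step 1.} We show that for some $c,\mu_0>0$,
\begin{equation}\label{cone}
N_0=0\quad\text{in}\quad\mathcal O:=\{|p|<c|\mu|,\ 0<|\mu|<\mu_0\}.
\end{equation}
By (F1), a curve $p=p(\mu)$ with $|p'|<\delta$ has no conormals in $\WF_A(N_0)$. We work in an interval where $|p_0'|\le\delta/8$. By (F3), $N_0$ vanishes near each point of the curve $p=p_0(\mu)$ with $\mu\ne0$.

Fix $\beta\in C_0^\infty((1/2,3/2))$ with $\beta\ge0$, $\beta(1)=1$ and $|\beta'|\le3$. For small $\mu_1\neq0$, consider the curves
\[
p=p_0(\mu)+r|\mu_1|\beta(\mu/\mu_1),\qquad 1/2\le\mu/\mu_1\le3/2,\qquad |r|\le\delta/4 .
\]
Their slopes are less than $\delta$ in absolute value, and the curve with $r=0$ misses $\supp N_0$. Suppose that one of them meets $\supp N_0$, and take one with the least $|r|$. At a common point we have $\beta>0$, so $N_0$ vanishes on one side of the curve near that point. This contradicts (F2). Hence $N_0(p,\mu_1)=0$ for $|p-p_0(\mu_1)|\le\delta|\mu_1|/4$. Since $p_0(\mu)=o(\mu)$, we get \eqref{cone} with $c=\delta/5$.

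\emph{Step 2.} In the sense of distributions, $\partial_\mu N_{k+1}=\partial_pN_k$. Therefore $\partial_\mu^kN_k=\partial_p^kN_0=0$ in $\mathcal O$. Thus $N_k(p,\cdot)$ is a polynomial on each of the two intervals $|p|/c<\pm\mu<\mu_0$.

Let $(p_j,\mu_j)\to(0,0)$ be tangent lines missing $\supp h$. We may assume that all $\mu_j$ are non-zero and have the same sign, say $\mu_j<0$. For large $j$, the point $(p_j,\mu_j)$ is in $\mathcal O$. Since $N_k(p_j,\cdot)$ vanishes near $\mu_j$, it vanishes for $-\mu_0<\mu<-|p_j|/c$. Letting $j\to\infty$, we get that
\begin{equation}\label{poly}
\text{$N_k(0,\mu)$ is zero for $-\mu_0<\mu<0$, and a polynomial for $0<\mu<\mu_0$.}
\end{equation}

\emph{Step 3.} We show that this polynomial is zero. Multiply each term in the representation of $h$ by a smooth cutoff that equals $1$ on $\supp h$ and vanishes near the origin. Away from the origin and near the $x_1$ axis, $x=(t,\mu t)$ defines analytic coordinates $(t,\mu)$. Near a point where it is tangent to the axis, an interface has the equation $\mu=\pm\tau^m$, where $m\ge2$ and $\tau=\tau(t)$ is an analytic coordinate. By a partition of unity, near $\mu=0$, the function $N_k(0,\mu)$ is smooth up to finitely many terms of the form $E(\pm\mu)$, where
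\[
E(\mu)=\int_{\tau^m<\mu}g(\tau,\mu)\,\d\tau,\qquad g\in C_0^\infty(\R^2).
\]
Set $\Psi(\tau,\mu)=\int_{-\infty}^\tau g(\tau',\mu)\,\d\tau'$, and expand it in a Taylor series at $(0,0)$.

If $m$ is odd, then $E(\mu)=\Psi(\mu^{1/m},\mu)$. A term $\mu^{i/m+l}$ has an integer exponent only if $m$ divides $i$, and it is then the same monomial on both sides of $\mu=0$. If $m$ is even, then $E=0$ for $\mu<0$, and $E(\mu)=\Psi(\mu^{1/m},\mu)-\Psi(-\mu^{1/m},\mu)$ for $\mu>0$. Only odd $i$ occur, so there are no integer exponents.

Consequently, $N_k(0,\mu)$ has asymptotic expansions in fractional powers as $\mu\to\pm0$, and the terms with integer exponents form the same power series in $\mu$ on both sides. By \eqref{poly}, $N_k(0,\mu)=0$ for $|\mu|<\mu_0$ and all $k$.

Polynomials in $1/t$ are dense in the continuous functions on a compact set not containing $t=0$. Hence $h(t,\mu t)=0$ for almost all $t$, whenever $|\mu|<\mu_0$. Since $h$ also vanishes near the origin, it vanishes in a neighborhood of $\ell_{y_0}$.
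\end{proof}

\section{The data near a tangent line}\label{sec_tangent}

\subsection{Integrals over short chords}
Use the coordinates \eqref{dual} at a point of non-zero curvature, so that $\psi''(0)>0$. By the Morse lemma, there is a smooth function $t(\tau,\mu)$ with $\partial_\tau t>0$ and
\[
\psi(t)-\mu t=p_0(\mu)+\tau^2.
\]
Lines with $p<p_0(\mu)$ miss the region $x_2>\psi(x_1)$ near the origin. The line $p=p_0(\mu)+\eps^2$ meets it in the chord with endpoints at $t_\pm:=t(\pm\eps,\mu)$. Given a smooth function $k(x)$ and a smooth weight $W>0$, the oriented integral
\begin{equation}\label{chord}
\int_{t_-}^{t_+}W(t,\eps,\mu)\,k(t,p+\mu t)\,\d t,\qquad p=p_0(\mu)+\eps^2,
\end{equation}
is a smooth function of $(\eps,\mu)$, for $\eps$ of either sign. We write $\equiv$ for equality of the Taylor series in $\eps$ at $\eps=0$.

\begin{lemma}\label{lem_abel}
The integral \eqref{chord} is $\equiv0$ for all $\mu$ in an open interval if and only if $k$ vanishes to infinite order on the corresponding arc of $\gamma$.
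\end{lemma}

\begin{proof}
On the chord, $\rho:=x_2-\psi(x_1)$ equals $\eps^2-\tau^2$. If $k=\rho^jk_j$ with $k_j$ smooth, the substitution $\tau=\eps r$ turns \eqref{chord} into
\[
\eps^{2j+1}\int_{-1}^1(1-r^2)^j\,W k_j\,\partial_\tau t\,\d r .
\]
The last integral tends to a positive multiple of the value of $k_j$ at the point of tangency, as $\eps\to0$. Both implications follow, the direct one by induction on $j$.
\end{proof}

In particular, if $k$ vanishes to infinite order on no arc, then \eqref{chord} is $\not\equiv0$ for a dense set of $\mu$.

\subsection{Free tangents}
Let $\Omega$ be an analytic domain.

\begin{definition}\label{def_free}
A \emph{free tangent} is a pair $(y,\theta)$, with $y\in\partial\Omega$ and $\theta$ a unit tangent vector at $y$, so that $y+t\theta\notin\bar\Omega$ for all $t>0$ and for all small $t<0$. Its \emph{shadow} is the half-line $\{y-t\theta;\ t>0\}$. We denote the set of free tangents by $\cF$.
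\end{definition}

Let $(y_0,\theta_0)\in\cF$. Choose coordinates in which $y_0=0$, $\theta_0=(1,0)$, and $\Omega$ is given by $x_2>\psi(x_1)$ near the origin. Then $\psi>0$ for small $x_1\ne0$, and by analyticity, $\psi''>0$ there as well. Away from $y_0$, the half-line in the direction $\theta_0$ stays at a positive distance from $\bar\Omega$. Hence $\cF$ is open in the unit tangent bundle of $\partial\Omega$.

The shadow of $(y_0,\theta_0)$ meets $\bar\Omega$ in a compact set. Fix $\chi\in C_0^\infty(\R^2)$ equal to $1$ near that set and to $0$ near $y_0$. A line close to $\ell_{y_0}$ then meets $\bar\Omega$ in a short chord near $y_0$, possibly empty, where $\chi=0$, and in a remaining part where $\chi=1$.

We now compare two pairs $(a,f)$ and $(\tilde a,\tilde f)$ in $\cP\times\cP$, and set
\[
h=\tilde a-a .
\]
We assume that
\begin{itemize}
\item[(A1)] $f=\tilde f=0$ and $a=\tilde a$ outside $\bar\Omega$;
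\item[(A2)] $f|_\Omega$ vanishes to infinite order on no arc of $\partial\Omega$.
\end{itemize}
Let $S$ consist of $\partial\Omega$ and the interfaces of both pairs.

\begin{proposition}\label{pr_jets}
Assume (A1), (A2) and $X_af=X_{\tilde a}\tilde f$. Let $(y,\theta)\in\cF$ be close to $(y_0,\theta_0)$, with $y$ regular. Then $I(\chi h)$ is smooth near $\ell_y$ and vanishes to infinite order at $\ell_y$.
\end{proposition}

\begin{proof}
Center the coordinates at $y$, with $\theta=(1,0)$. Near $y$, there are smooth functions so that
\[
a=a^0+b\one_\Omega,\qquad \tilde a=a^0+\tilde b\one_\Omega,\qquad f=\varphi\one_\Omega,\qquad \tilde f=\tilde\varphi\one_\Omega .
\]
Let $a'=a-\eta b\one_\Omega$ and $\tilde a'=\tilde a-\eta\tilde b\one_\Omega$, where $\eta$ is a smooth cutoff with small support, equal to $1$ near $y$. Both are smooth near $y$, and $\tilde a'-a'=\chi h$ on the lines near $\ell_y$.

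We mark with $+$ the direction of such a line that is close to $\theta$, and with $-$ the opposite one. For $x$ near $y$, let $w_\pm=e^{-Ba'}$ in those two directions. The corresponding weights for $\tilde a'$ are $w_+$ and $Tw_-$, where
\[
T=e^{-I(\chi h)} .
\]
Let $G_\pm$ and $\tilde G_\pm$ be $X_{a'}(\chi f)$ and $X_{\tilde a'}(\chi\tilde f)$ in the two directions. Since $y$ is regular, $w_\pm$ are smooth, and $I(\chi h)$, $G_\pm$, $\tilde G_\pm$ are smooth functions of $(p,\mu)$ near $\ell_y$.

On the line $p=p_0(\mu)+\eps^2$, with $\d s=(1+\mu^2)^{1/2}\d t$, define
\[
Y=\int_{t_-}^{t_+}b\,\d s,\qquad
J_-=\int_{t_-}^{t_+}w_-\varphi\,e^{-\int_{t_-}^tb\,\d s}\,\d s,\qquad
J_+=\int_{t_-}^{t_+}w_+\varphi\,e^{-\int_t^{t_+}b\,\d s}\,\d s .
\]
Define $\tilde Y$, $\tilde J_\pm$ in the same way from $\tilde b$, $\tilde\varphi$, with the same weights $w_\pm$. All of them are smooth in $(\eps,\mu)$. Changing the sign of $\eps$ keeps the line and exchanges $t_+$ and $t_-$. Therefore,
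\begin{equation}\label{refl}
J_-(-\eps)=-e^{Y(\eps)}J_-(\eps),\qquad \tilde J_-(-\eps)=-e^{\tilde Y(\eps)}\tilde J_-(\eps),
\end{equation}
while $T$ is even in $\eps$.

For $p<p_0(\mu)$ there is no chord, and the equality of the data reads $G_\pm=\tilde G_\pm$. By smoothness, $G_\pm\equiv\tilde G_\pm$. Now let $p=p_0(\mu)+\eps^2$, $\eps>0$. In the direction $-$, the chord precedes the rest of the body; in the direction $+$, it follows it. There is no source on the free side. The equality of the data therefore reads
\[
G_-+J_-=\tilde G_-+T\tilde J_-,\qquad e^{-Y}G_++J_+=e^{-\tilde Y}\tilde G_++\tilde J_+ .
\]
Taylor series are determined by the values for $\eps>0$, so
\begin{equation}\label{two}
J_-\equiv T\tilde J_-,\qquad e^{-Y}G_++J_+\equiv e^{-\tilde Y}G_++\tilde J_+ .
\end{equation}

Replace $\eps$ by $-\eps$ in the first relation and use \eqref{refl}. We get
\[
e^{Y}J_-\equiv e^{\tilde Y}T\tilde J_-\equiv e^{\tilde Y}J_- .
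\]
By (A2) and Lemma~\ref{lem_abel}, $J_-\not\equiv0$ for a dense set of $\mu$. For those $\mu$ we get $Y\equiv\tilde Y$, and by the continuity of the Taylor coefficients, this holds for all small $\mu$. By Lemma~\ref{lem_abel}, $\tilde b-b$ vanishes to infinite order on $\partial\Omega$ near $y$. In particular, it is $O(\eps^\infty)$ on the chord.

The second relation in \eqref{two} now gives $J_+\equiv\tilde J_+$. Up to $O(\eps^\infty)$, the difference $\tilde J_+-J_+$ is an integral of the form \eqref{chord} with $k=\tilde\varphi-\varphi$. Hence $\tilde\varphi-\varphi$ vanishes to infinite order on $\partial\Omega$ near $y$ as well.

It follows that $\tilde J_-\equiv J_-$, and \eqref{two} gives $(T-1)J_-\equiv0$. As before, $T\equiv1$ for a dense set of $\mu$, and then for all small $\mu$. Thus all $p$ derivatives of $I(\chi h)$ vanish on the curve $p=p_0(\mu)$, which proves the proposition.
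\end{proof}

\section{The non-linear Identification Problem}\label{sec_nonlin}

\subsection{The main result}
For an analytic domain $\Omega\subset\R^n$, let $\hat\Omega$ be the complement of the unbounded component of $\R^n\setminus\bar\Omega$. This is the closed body with its cavities filled. Set
\[
\St(\Omega)=\{x;\ [x,z]\subset\hat\Omega\ \text{for all }z\in\hat\Omega\}.
\]
This set is compact and convex, and it may be empty. It is always empty when $\hat\Omega$ is not connected.

\begin{theorem}\label{thm_main}
Let $\Omega\subset\R^2$ be an analytic domain, and let $a,f,\tilde a,\tilde f\in\cP$ satisfy (A1) and (A2). If $X_af=X_{\tilde a}\tilde f$, then
\[
\supp(\tilde a-a)\subset\St(\Omega).
\]
If $\St(\Omega)$ has empty interior, in particular if $\hat\Omega$ is not star-shaped, then $\tilde a=a$ and $\tilde f=f$.
\end{theorem}

The first lemma finds a shadow through each point of $\Omega\setminus\St(\Omega)$. For $x\in\Omega$, set
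\[
R(\theta)=\max\{t;\ x+t\theta\in\bar\Omega\}>0 .
\]

\begin{lemma}\label{lem_exit}
Let $n\ge2$ and $x\in\Omega\setminus\St(\Omega)$. Then there is $\theta$ with $\liminf_{\theta'\to\theta}R(\theta')<R(\theta)$. For such $\theta$ and $y=x+R(\theta)\theta$, the pair $(y,\theta)$ is a free tangent, and $x$ lies in its shadow.
\end{lemma}

\begin{proof}
The function $R$ is upper semicontinuous. Suppose that it is continuous. Then $\{x+t\theta;\ t>R(\theta)\}$ is an open connected set disjoint from $\bar\Omega$, with boundary in $\bar\Omega$. It is therefore the unbounded component of $\R^n\setminus\bar\Omega$, and $x\in\St(\Omega)$. This proves the first claim.

The line through $x$ in the direction $\theta$ meets $\partial\Omega$ in finitely many points. Hence the points $y-t\theta$ with $t>0$ small are either all in $\Omega$ or all outside $\bar\Omega$. In the first case, $R$ would be lower semicontinuous at $\theta$. So the second case holds. The line does not cross $\partial\Omega$ at $y$, and it is therefore tangent to it.
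\end{proof}

\begin{proposition}\label{pr_shadow}
Under the assumptions of Theorem~\ref{thm_main}, no shadow meets $\supp h$.
\end{proposition}

\begin{proof}
Call a free tangent \emph{good} if its shadow misses $\supp h$, and \emph{bad} otherwise. Near a fixed $(y_0,\theta_0)\in\cF$, with $\chi$ as in Section~\ref{sec_tangent}, a free tangent $(y,\theta)$ is good exactly when $\ell_y$ misses $\supp(\chi h)$. This is an open condition. By Lemma~\ref{lem_reg} and Proposition~\ref{pr_jets}, the function $\chi h$ satisfies the assumptions of Proposition~\ref{pr_sweep} on a small arc around $y_0$. So the condition is closed as well. Each connected component of $\cF$ is therefore either good or bad. Since $\cF$ is subanalytic, there are finitely many components \cite{BM}. We orient each of them so that $y$ moves in the direction $\theta$.

\emph{Step 1.} Let $Q$ be the convex hull of $\bar\Omega$. We claim that $(y,\theta)\in\cF$ is good if $\ell_y$ is a supporting line of $Q$. Take coordinates with $y=0$, $\theta=(1,0)$ and $\bar\Omega\subset\{x_2\ge0\}$. The tangent at $x_1=s$, with $s>0$ small, lies below the graph of $\psi$ for $0\le x_1<s$, and in $\{x_2<0\}$ for $x_1\le0$. Its shadow misses $\bar\Omega$, so it is good. It belongs to the same component as $(y,\theta)$, which proves the claim.

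\emph{Step 2.} Suppose that there is a bad component. If it were a whole circle, it would correspond to a convex curve. The free half-lines would then cover the exterior of that curve, so its tangents would support $Q$, contrary to Step~1. Thus the component is an open arc, with a forward endpoint $(y_e,\theta_e)\notin\cF$.

The open half-line from $y_e$ in the direction $\theta_e$ is a limit of half-lines missing $\Omega$, so it misses $\Omega$. The boundary is strictly convex just behind $y_e$, so $y_e-t\theta_e\notin\bar\Omega$ for small $t>0$. Since $(y_e,\theta_e)\notin\cF$, the open half-line must touch $\partial\Omega$. Let $y'$ be the last of the finitely many points where it does. Then $(y',\theta_e)\in\cF$.

The shadow of $(y',\theta_e)$ contains the closed half-line $\{y_e-t\theta_e;\ t\ge0\}$. If it missed the compact set $\supp h$, the points of our arc close to its endpoint would be good. Hence $(y',\theta_e)$ is bad.

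\emph{Step 3.} Follow the component of $(y',\theta_e)$ forward to its endpoint, jump as in Step~2, and continue. There are finitely many components, so we eventually run through a closed cycle. Along this cycle the directed line varies continuously, and it is always the line of a bad free tangent. The point $y$ always moves, or jumps, in the direction $\theta$.

By Step~1, each of those lines meets the interior of $Q$. The point $z$ where it leaves $Q$ therefore varies continuously. We have $z\notin\bar\Omega$. Indeed, $z=y+t\theta$ with $t\ge0$, and $t=0$ would give $y\in\partial Q$, making $\ell_y$ a supporting line.

Thus $z$ stays in one component of $\partial Q\setminus\bar\Omega$. Such a component contains no extreme point of $Q$, so it is an open segment. Let $\nu$ be its outer normal. Then $\theta\cdot\nu>0$ along the whole cycle, so $y\cdot\nu$ increases strictly. This is impossible on a closed cycle.
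\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Lemma~\ref{lem_exit} and Proposition~\ref{pr_shadow}, $h=0$ in $\Omega\setminus\St(\Omega)$. By (A1), $h=0$ outside $\bar\Omega$. Since $\partial\Omega$ has measure zero, $\supp h\subset\St(\Omega)$. If this convex set has empty interior, then $h=0$. In that case $X_a(\tilde f-f)=0$, and Proposition~\ref{pr_inj} gives $\tilde f=f$.
\end{proof}

\begin{remark}
To determine $a$, we used the data only in an arbitrarily small neighborhood of the lines of free tangents, in both directions.
\end{remark}

\begin{remark}
The contour of a connected body does not have to be known. Suppose that $(a,f)$ and $(\tilde a,\tilde f)$ vanish outside connected analytic domains $\Omega$ and $\tilde\Omega$, respectively, and that each source satisfies (A2) for its own domain. By Lemma~\ref{lem_reg}, some supporting line of the convex hull of $\Omega\cup\tilde\Omega$ touches it at a regular point, say of $\partial\Omega$. If that point were not on $\partial\tilde\Omega$, then $X_{\tilde a}\tilde f$ would vanish near the line, while $X_af$ would not, by Lemma~\ref{lem_abel}. So equal data force the two outer boundaries to be the same curve, and Theorem~\ref{thm_main} applies to its interior.
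\end{remark}

\subsection{Inclusions of the source}
The next result concerns perturbations of $a$ supported in a given compact set, as in \cite{Stefanov}. The set may be trapping, and the perturbation may be large.

\begin{theorem}\label{thm_incl}
Let $a,f,\tilde a,\tilde f\in\cP$, with $\tilde a-a$ supported in a compact convex set $K\subset\R^2$. Let $D$ be a convex analytic domain with $\bar D\cap K=\emptyset$. Assume that $a$ is smooth near $\partial D$, and that the jump of $f$ across $\partial D$ vanishes to infinite order on no arc. If $X_af=X_{\tilde a}\tilde f$, then $\tilde a=a$ and $\tilde f=f$.
\end{theorem}

\begin{proof}
Let $S$ consist of $\partial D$ and all interfaces, and let $y\in\partial D$ be regular. Near $y$, the functions $f-\varphi\one_D$ and $\tilde f-\tilde\varphi\one_D$ are smooth for some smooth $\varphi$, $\tilde\varphi$. Since $K$ is convex, one of the two tangent half-lines from $y$ misses $K$. Mark its direction with $+$. For $x$ near $y$ and lines near $\ell_y$, we have $Bh=0$ in the direction $+$, and $Bh=Ih$ in the direction $-$.

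Each data function is a smooth function of $(p,\mu)$ plus an integral over the chord of $D$. The smooth parts agree for $p<p_0(\mu)$, hence to infinite order at $p=p_0(\mu)$. With $w_\pm=e^{-Ba}$ in the two directions, we get
\[
\int_{t_-}^{t_+}w_+\varphi\,\d s\equiv\int_{t_-}^{t_+}w_+\tilde\varphi\,\d s,\qquad
\int_{t_-}^{t_+}w_-\varphi\,\d s\equiv e^{-Ih}\int_{t_-}^{t_+}w_-\tilde\varphi\,\d s .
\]
By Lemma~\ref{lem_abel}, the first relation shows that $\tilde\varphi-\varphi$ vanishes to infinite order on $\partial D$ near $y$. The second one then gives $Ih\equiv0$ for a dense set of $\mu$, hence for all small $\mu$.

By Proposition~\ref{pr_sweep}, the set of $y\in\partial D$ with $\ell_y\cap\supp h=\emptyset$ is closed. It is also open. It is not empty, because $\bar D$ and $K$ can be separated by a line. So all tangents miss $\supp h$. They cover the complement of $D$, and therefore $h=0$. It remains to apply Proposition~\ref{pr_inj}.
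\end{proof}

Taking $K=\St(\Omega)$, we get the following.

\begin{corollary}\label{cor_incl}
Under the assumptions of Theorem~\ref{thm_main}, suppose that $(a,f)$ has an inclusion $D$ as in Theorem~\ref{thm_incl} with $\bar D\cap\St(\Omega)=\emptyset$. Then $X_af=X_{\tilde a}\tilde f$ implies $\tilde a=a$ and $\tilde f=f$.
\end{corollary}

\subsection{Higher dimensions}
Formula \eqref{X} defines $X_af$ on all directed lines in $\R^n$.

\begin{theorem}\label{thm_n}
Let $\Omega\subset\R^n$, $n\ge3$, be an analytic domain. Let $a,f,\tilde a,\tilde f\in\cP$ satisfy (A1), and assume that $|f|$ is bounded below by a positive constant in $\Omega$ near $\partial\Omega$. Then the conclusions of Theorem~\ref{thm_main} hold.
\end{theorem}

\begin{proof}
Let $x\in\Omega\setminus\St(\Omega)$, and take $\theta$, $y$ as in Lemma~\ref{lem_exit}. Choose $r>0$ so small that $y-r\theta\notin\bar\Omega$ and $\liminf_{\theta'\to\theta}R(\theta')<R(\theta)-r$. Let $U$ be a ball centered at $y-r\theta$ whose closure misses $\bar\Omega$.

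There is $\theta_1$ close to $\theta$ with $R(\theta_1)<R(\theta)-r$ and $z_1:=x+(R(\theta)-r)\theta_1\in U$. The closed half-line from $z_1$ in the direction $\theta_1$ misses $\bar\Omega$. There is also $y_1\in\Omega$ so close to $y$ that the segment $[x,y_1]$ contains a point $z\in U$.

Let $\Pi$ be a two-dimensional plane through $x$, $y_1$, $z_1$. The segment $[z,z_1]$ and the half-line join $z$ to infinity in $\Pi\setminus\bar\Omega$. So the slice $\Omega\cap\Pi$, with its cavities filled, contains $y_1$ but not $z$, and it is not star-shaped about $x$. These properties survive a small translation of the whole configuration, with $\Omega$ fixed. Hence there is a ball $V\ni x$ so that for each plane $\Pi'$ parallel to $\Pi$, the filled slice $\Omega\cap\Pi'$ is star-shaped about no point of $V\cap\Pi'$.

By Sard's theorem, almost every $\Pi'$ is transversal to $\partial\Omega$ and to all interfaces. Theorem~\ref{thm_main} applies in such a plane and gives $h=0$ in $V\cap\Pi'$. By Fubini's theorem, $h=0$ in $V$. Thus $\supp h\subset\St(\Omega)$. If $h=0$, then Proposition~\ref{pr_inj}, applied in parallel planes, gives $\tilde f=f$.
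\end{proof}

\section{The radial case}\label{sec_radial}

The radial examples of \cite[Section~7]{Stefanov} show that (A2) cannot be dropped. Indeed, they give different smooth pairs with equal data, supported in any prescribed disk. That disk can be placed inside any $\Omega$. A small change in the construction shows that the geometric assumption cannot be dropped either.

\begin{proposition}
Let $\Omega$ be the unit disk, and let $\tilde a\in C_0^\infty(\Omega)$ be radial. Then there is $f_1\in C_0^\infty(\Omega)$ with
\[
X_{\tilde a}\one_\Omega=X_0(\one_\Omega+f_1).
\]
\end{proposition}

\begin{proof}
The difference $X_{\tilde a}\one_\Omega-X_0\one_\Omega$ is invariant under rotations and reflections. It is therefore an even function of the signed distance from the line to the origin. It vanishes on the lines missing $\supp\tilde a$, and it is smooth. Such a function satisfies the moment conditions for the Radon transform. Helgason's range and support theorems \cite{Helgason} give $f_1$.
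\end{proof}

These pairs satisfy (A1) and (A2), and $\supp\tilde a$ can be any closed concentric disk inside $\Omega$. So for the disk, the set $\St(\Omega)=\bar\Omega$ in Theorem~\ref{thm_main} cannot be replaced by a smaller one. By the same theorem, the non-uniqueness disappears when a second emitting disk is placed anywhere beside the first.

\appendix
\section{Injectivity of $X_a$ for a bounded attenuation}

The injectivity of $X_a$ is due to \cite{ABK,Novikov} and is usually stated for more regular $a$. Since our attenuations have jumps, we include a proof. It is the argument with holomorphic integrating factors, in the form given in \cite{SU}.

\begin{proposition}\label{pr_inj}
Let $a,f\in L^\infty(\R^2)$ be real valued and compactly supported. If $X_af=0$, then $f=0$.
\end{proposition}

\begin{proof}
The function
\[
u(x,\theta)=\int_{-\infty}^0e^{-\int_t^0a(x+s\theta)\,\d s}f(x+t\theta)\,\d t
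\]
is real and bounded, and it solves $(\theta\cdot\partial_x+a)u=f$. Since $X_af=0$, it vanishes for large $|x|$. Write $z=x_1+\i x_2$ and $\theta=e^{\i\phi}$, so that $\theta\cdot\partial_x=e^{\i\phi}\partial+e^{-\i\phi}\bar\partial$. A subscript will denote a Fourier coefficient in $\phi$.

The function $m=\frac12\big(Ba(x,-\theta)-Ba(x,\theta)\big)$ is real, bounded and odd in $\theta$, and $\theta\cdot\partial_xm=a$. In polar coordinates, we find
\[
m_1(z)=\frac1{2\pi}\int\frac{a(\zeta)}{z-\zeta}\,\d A(\zeta),
\]
so $2\bar\partial m_1=a$. Set $G=2\sum_{j>0}m_je^{\i j\phi}$. Then $\operatorname{Re}G=m$. Comparing Fourier coefficients, we get $\theta\cdot\partial_xG=a$. The functions $e^{\pm G}$ are bounded and have no negative Fourier modes.

The function $v=e^Gu$ is bounded and compactly supported. Differentiating along almost every line, we get $\theta\cdot\partial_xv=e^Gf$. Hence $\partial v_{j-1}+\bar\partial v_{j+1}=0$ for $j<0$. Taking the Fourier transform in $x$, we see that $\|v_{j-1}\|_{L^2}=\|v_{j+1}\|_{L^2}$ for $j<0$. These norms are square summable, so $v_j=0$ for $j\le0$. Then $u=e^{-G}v$ has only positive modes. Since $u$ is real, $u=0$, and therefore $f=0$.
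\end{proof}

\end{document}
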